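\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\lev}{{\rm Lev}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\force}{\Vdash}
\newcommand{\restr}{\upharpoonright}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ZZ}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The Super Tree Property for Almost All Regular Cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E35, 03E55, 03E05}
\keywords{super tree property, supercompact cardinals, forcing.}

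\begin{abstract}
From an inaccessible limit of supercompact cardinals, we build a model of ZFC in which every regular $\kappa\geq\aleph_2$ has the super tree property, unless $\kappa$ is the double successor of a singular strong limit cardinal. These exceptions occur in every model of the Singular Cardinals Hypothesis. The continuum, and with it the first exception, can be made as large as we wish.
\end{abstract}

\maketitle

\section{Introduction}

Several large cardinal notions split into two parts: inaccessibility, and a combinatorial principle that also makes sense at successor cardinals. For weak compactness the principle is the tree property. For strong compactness and supercompactness it is, respectively, the \emph{strong} and the \emph{super tree property} (Jech \cite{Jech}, Magidor \cite{Magidor}; see \S\ref{sstp}). Magidor asked whether all regular cardinals above $\aleph_1$ can have the tree property at once, and the same question has been raised for the two stronger principles \cite{HS}.

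Weiss \cite{Weiss} showed that any single $\aleph_n$ with $n\geq 2$ can have the super tree property. Fontanella \cite{Fontanella} and Unger \cite{UngerCF} proved that all of them have it in the model of Cummings and Foreman \cite{CF}. Hachtman and Sinapova \cite{HS} obtained it at $\aleph_{\omega+1}$. Adkisson \cite{Adk1} showed that in Neeman's model \cite{Neeman} the super tree property at the $\aleph_n$'s coexists with the strong tree property at $\aleph_{\omega+1}$. Extending work of Golshani and Hayut \cite{GH}, he also obtained the super tree property on any countable initial segment of the successors of singular cardinals \cite{Adk2}. For the ordinary tree property, Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{six} reached the interval $[\aleph_2,\aleph_{\omega^2+3}]$, with $\aleph_{\omega^2}$ strong limit.

By a theorem of Specker \cite{Specker}, $2^\nu=\nu^+$ implies that the tree property fails at $\nu^{++}$. So under the Singular Cardinals Hypothesis (SCH) we must leave out the double successors of singular strong limit cardinals. We prove that no other regular cardinal above $\aleph_1$ need be left out.

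\begin{theorem}\label{mainA}
Let $\Theta$ be the least inaccessible limit of supercompact cardinals and let $\alpha<\Theta$. In some generic extension, $\Theta$ is inaccessible and $V_\Theta$ satisfies the following:
\begin{enumerate}
\item $2^{\aleph_0}>\aleph_\alpha$, and $2^\nu=\nu^+$ for every singular strong limit $\nu$;
\item a regular $\kappa\geq\aleph_2$ has the super tree property if, and only if, it is not the double successor of a singular strong limit cardinal.
\end{enumerate}
\end{theorem}

In particular, all regular cardinals from $\aleph_2$ to $\beth_\omega^+$ have the super tree property in this model. The same construction gives:

\begin{theorem}\label{mainB}
Under the same hypothesis, there is a generic extension in which $2^{\aleph_0}$ is the least weakly inaccessible cardinal and every regular $\kappa$ with $\aleph_2\leq\kappa<2^{\aleph_0}$ has the super tree property.
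\end{theorem}

We do not settle the question for \emph{all} regular cardinals. A positive answer would require SCH to fail above a cardinal with the strong tree property; see \cite[Question 1.1]{Adk3}.

As in Mitchell \cite{Mitchell}, we interleave collapses with Cohen forcing. As in Abraham \cite{Abraham} and in \cite{CF}, a Laver function anticipates the term forcing for the rest of the iteration. In \cite{CF} the quotient of the term forcing by the actual forcing is closed, so it adds no branches. That argument is not available when Cohen reals are added far above the cardinal under consideration. Our remedy is to add many two-valued coordinates, called \emph{switches}, each of which depends on only a small part of the earlier forcing. They allow us to run splitting arguments in the quotient as though it were closed.

At successors of singular cardinals we start from the arguments of Magidor and Shelah \cite{MS} and of \cite{HS}. We replace their choice of an auxiliary cardinal to be collapsed by a diagonalization inside a closed forcing. This treats all singular cardinals, of all cofinalities, at the same time.

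The plan of the paper is the following. \S\ref{prelim} and \S\ref{sstp} contain the background. We define the iteration in \S\ref{iteration} and study its term forcings in \S\ref{term}. The switches are put to use in \S\ref{splitting}. In \S\ref{preservation} we prove three preservation theorems, and in \S\ref{final} we deduce the main results.

\section{Preliminaries and Notation}\label{prelim}

Posets are preorders with a largest element $\one$, and $p\leq q$ means that $p$ is stronger than $q$. A poset is \emph{$\kappa$-closed} (\emph{$\kappa$-directed closed}) if its decreasing sequences (directed subsets) of size less than $\kappa$ have lower bounds.

A \emph{projection} is an order preserving $\pi:\QQ\to\PP$ such that $\pi(\one)=\one$ and, whenever $p\leq\pi(q)$, some $q'\leq q$ has $\pi(q')\leq p$. If $G\subseteq\PP$ is generic, the \emph{quotient} is $\QQ/G:=\pi^{-1}[G]$. Forcing with it gives a $\QQ$-generic filter that induces $G$. A dense subset of $\QQ$ in the ground model meets the quotient in a dense set.

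A pair of models $V\subseteq W$ has \emph{$\kappa$-covering} if every subset of $V$ of size less than $\kappa$ in $W$ is contained in a set of size less than $\kappa$ in $V$. It has \emph{$\kappa$-approximation} if a function $b:\mu\to 2$ of $W$ lies in $V$ whenever $b\restr X\in V$ for all $X\in([\mu]^{<\kappa})^V$.

\begin{lemma}[Easton, see \cite{CF}]
Let $\kappa$ be regular and uncountable, $\Ab$ be $\kappa$-c.c.\ and $\TT$ be $\kappa$-closed. Then $\TT$ adds no sequences of ordinals of length less than $\kappa$ over $V[\Ab]$, and $(V,V[\Ab\times\TT])$ has $\kappa$-covering.
\end{lemma}

\begin{lemma}[Unger {\cite[Lemma 2.4]{UngerAt}}]\label{unger}
If $\kappa$ is regular and uncountable and $\QQ\times\QQ$ is $\kappa$-c.c., then $(V,V[\QQ])$ has $\kappa$-approximation.
\end{lemma}

For $\kappa$ inaccessible, call a poset \emph{$\kappa$-local} if its conditions are functions whose sizes are bounded below $\kappa$, each argument takes fewer than $\kappa$ values, and the union of two conditions that agree on their common domain is their greatest lower bound.

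\begin{lemma}\label{local}
A $\kappa$-local poset is $\kappa$-c.c. Suppose $\pi:\QQ\to\PP$ is a projection between $\kappa$-local posets which is the identity or a restriction $q\mapsto q\restr Z$. Then $(\QQ/G)^2$ is $\kappa$-c.c.\ in $V[G]$, so the quotient extension has $\kappa$-approximation.
\end{lemma}

\begin{proof}
The first statement follows from the $\Delta$-system lemma. The triples $(p,q_0,q_1)$ with $p\leq\pi(q_0),\pi(q_1)$ are dense in $\PP\ast(\QQ/\dot G)^2$. Among $\kappa$ such triples, two agree componentwise on their common domains, and their componentwise union is a common extension. Now apply Lemma \ref{unger}.
\end{proof}

We also use the following standard results.
\begin{enumerate}
\item (Laver \cite{Laver}) A supercompact $\kappa$ carries a \emph{Laver function} $\ell:\kappa\to V_\kappa$. That is, for all $x$ and all large enough $\Lambda$ there is $j:V\to M$ with critical point $\kappa$, $j(\kappa)>\Lambda$, ${}^\Lambda M\subseteq M$ and $j(\ell)(\kappa)=x$.
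\item (Apter \cite{Apter}; see also \cite[\S2.2]{six}) If $\Theta$ is inaccessible, an Easton iteration preserving its inaccessibility makes every supercompact $\kappa<\Theta$ \emph{indestructible}, that is, supercompact in all $\kappa$-directed closed extensions.
\item (Silver) An embedding $j:V\to M$ lifts to $V[G]\to M[G^*]$ whenever $G^*$ is generic for the image forcing over $M$ and $j[G]\subseteq G^*$.
\item (Solovay \cite{Solovay}) $2^\nu=\nu^+$ for every singular strong limit $\nu$ above a supercompact cardinal.
\item (Menas \cite{Menas}) For every club $C\subseteq[\mu]^{<\kappa}$ there is $h:[\mu]^{<\omega}\to[\mu]^{<\kappa}$ such that $C$ contains all infinite $X\in[\mu]^{<\kappa}$ closed under $h$.
\end{enumerate}

\section{The Strong and the Super Tree Properties}\label{sstp}

We follow the terminology of \cite{Fontanella}. Let $\kappa\geq\aleph_2$ be regular and $\mu\geq\kappa$.

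\begin{definition}
A \emph{$(\kappa,\mu)$-tree} is a set $F$ of functions $f:X\to2$ with $X\in[\mu]^{<\kappa}$, closed under restrictions, such that every level $\lev_X:=\{f\in F;\ \dom(f)=X\}$ is nonempty and of size less than $\kappa$. A \emph{cofinal branch} is a function $b:\mu\to2$ with $b\restr X\in F$ for all $X\in[\mu]^{<\kappa}$. An \emph{$F$-level sequence} is a function $D$ that chooses $D(X)\in\lev_X$ for each $X$. A cofinal branch $b$ is \emph{ineffable} for $D$ if $\{X;\ b\restr X=D(X)\}$ is stationary.
\end{definition}

\begin{definition}
The cardinal $\kappa$ has the \emph{strong tree property} if, for all $\mu\geq\kappa$, every $(\kappa,\mu)$-tree has a cofinal branch. It has the \emph{super tree property} if, for all $\mu\geq\kappa$, every level sequence of every $(\kappa,\mu)$-tree has an ineffable branch.
\end{definition}

The super tree property implies the strong one, which implies the tree property. When we speak of a cofinal branch of $F$ in an outer model, $X$ still ranges over the sets of the model in which $F$ is a tree. For a set of functions $B$, we let $B\restr X:=\{b\restr X;\ b\in B\}$.

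\section{The Iteration}\label{iteration}

Let $\Theta$ be the least inaccessible limit of supercompact cardinals and let $S$ be the set of supercompact cardinals below $\Theta$. Passing to a generic extension, still called $V$, we assume that the members of $S$ are indestructible. The limit points of $S$ below $\Theta$ are singular.

The \emph{grades} are $\omega$, $\omega_1$, the members of $S$, and the successors of the limit points of $S$ below $\Theta$. They will be the regular cardinals below $\Theta$ of the final model. We write $\sigma'$ for the least grade above $\sigma$. The \emph{successor grades}, those of the form $\sigma'$, are $\omega_1$ and the members of $S$.

\begin{definition}
A \emph{scheme} is a set $I$ of \emph{coordinates}, where each $t\in I$ has a grade $\gr(t)$, a \emph{memory} $e(t)\subseteq I$ and a name $\dot\QQ_t$, such that:
\begin{enumerate}
\item the relation $s\in e(t)$ is transitive and well-founded, and it implies $\gr(s)\leq\gr(t)$;
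\item $\dot\QQ_t$ is a $\PP_{e(t)}$-name for a $\gr(t)$-directed closed poset;
\item if $\gr(t)=\omega$, then $e(t)$ is empty and $\QQ_t$ is finite; otherwise both have size less than $\gr(t)'$.
\end{enumerate}
A set $Z\subseteq I$ is \emph{hereditary} if $e(t)\subseteq Z$ for all $t\in Z$. For such $Z$, the poset $\PP_Z$ is defined by recursion as follows. A condition is a partial function $p$ on $Z$ whose domain has fewer than $\sigma$ elements of grade $\sigma$, for each $\sigma$, and $p(t)$ is a $\PP_{e(t)}$-name forced by $\one$ to be in $\dot\QQ_t$. We read $p(t)=\one$ off the domain. We let
$$p\leq q\quad\text{iff}\quad p\restr e(t)\force p(t)\leq q(t)\ \text{ for all }t.$$
The forcing of the scheme is $\PP:=\PP_I$.
\end{definition}

From each class of names forced to be equal we use only one, of least rank. Restriction to a hereditary $Z$ is a projection onto $\PP_Z$, and $G_Z$ denotes the induced generic filter. Subscripts such as $I_{<\sigma}$, $\PP_{<\sigma}$, $p_{[\sigma,\kappa)}$, $p_{\geq\kappa}$ indicate restriction to the given range of grades. We write:
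\begin{itemize}
\item $p\approx q$ if $p\leq q\leq p$;
\item $p\leq^*q$ if $\one\force p(t)\leq q(t)$ for all $t$;
\item $p\leq_\sigma q$ if $p\leq q$ and $p_{<\sigma}=q_{<\sigma}$.
\end{itemize}

By induction, $\PP_{e(t)}$ and the set of possible values $p(t)$ have size less than $\gr(t)'$. Hence $\PP_{<\kappa}$ is $\kappa$-local for $\kappa\in S$. Also $\PP_{<\omega_1}$ is c.c.c., being a finite support product of finite posets.

For $p,q\in\PP$, let $[p,q]$ be the condition whose value at $t$ names $p(t)$ if $p\restr e(t)$ is in the generic filter, and names $q(t)$ otherwise.

\begin{lemma}\label{mix}
\begin{enumerate}
\item If $p\restr e(t)\force p'(t)=p(t)$ for all $t$, then $p'\approx p$. In particular, this holds if $p'$ agrees at each coordinate with $p$ or with $[p,q]$.
\item If $p\leq r$ and $q\leq^*r$, then $[p,q]\leq^*r$. In particular, $p\leq q$ implies $[p,q]\leq^*q$.
\item The order $\leq_\sigma$ is $\sigma$-closed.
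\end{enumerate}
\end{lemma}

\begin{proof}
In (1), clearly $p\leq p'$, and $p'\restr e(t)\leq p\restr e(t)$ follows by induction on $t$. Item (2) is immediate. For (3), let $\langle p_i\rangle$ be decreasing. Keep the common part below $\sigma$, and at each other $t\in\bigcup_i\dom(p_i)$ let $p(t)$ name a lower bound of the $p_i(t)$, if there is one. By induction on $t$, the condition $p\restr e(t)$ is below every $p_i\restr e(t)$. So it forces that $\langle p_i(t)\rangle$ is decreasing and that $p(t)$ is a lower bound.
\end{proof}

We now define our scheme. Fix a Laver function $\ell_\kappa$ for each $\kappa\in S$. Fix also a nondecreasing function $E$ from the grades to $S\cup\{\Theta\}$ such that $E(\sigma)\geq\sigma''$. It will be the continuum function of the final model.

\begin{definition}\label{mainscheme}
The \emph{main scheme} $I$ is defined by recursion on the grade $\sigma$. It has two kinds of coordinates.
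\begin{enumerate}
\item A \emph{switch} of grade $\sigma$ is a triple $t=(\sigma,c,\eta)$, where $c\subseteq I_{<\sigma}$, $|c|<\sigma$ and $\eta<E(\sigma)$. The poset $\QQ_t$ consists of $\one$ and two incompatible conditions $0,1$; the one chosen by the generic filter is the \emph{value} of $t$. The memory $e(t)$ is the least hereditary $e\supseteq c\cup(I_{<\sigma}\cap V_\sigma)$ that contains every switch $(\rho,d,\zeta)$ with $\zeta<\rho<\sigma$ and $d\subseteq e$.
\item For $\sigma\geq\omega_1$, a \emph{Laver coordinate} of grade $\sigma$ is an inaccessible $\alpha$ with $\sigma<\alpha<\sigma'$. Its memory is $I\cap V_\alpha$. We let $\dot\QQ_\alpha$ be $\ell_{\sigma'}(\alpha)$ if this is a $\PP_{e(\alpha)}$-name for a $\sigma$-directed closed poset, and a name for ${\rm Coll}(\sigma,\alpha)$ otherwise.
\end{enumerate}
\end{definition}

\begin{lemma}\label{memory}
This defines a scheme, and the following hold.
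\begin{enumerate}
\item For $\kappa\in S$, the set $K_\kappa:=I\cap V_\kappa$ is a hereditary subset of $I_{<\kappa}$, and $K_\kappa\subseteq e(t)$ whenever $\gr(t)\geq\kappa$.
\item If $\eta<\sigma<\gr(t)$ and $c\subseteq e(t)\cap I_{<\sigma}$ has size less than $\sigma$, then $e(t)$ contains the switch $(\sigma,c,\eta)$, whose own memory includes $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The memory of a switch of grade $\sigma$ lies in $I_{<\sigma}$. It is obtained by closing off in $\sigma$ steps, so it has size at most $2^{|V_\sigma|}$. If $\alpha$ is inaccessible, then $I\cap V_\alpha$ contains every switch $(\rho,d,\zeta)$ with $\zeta<\rho<\alpha$ and $d\subseteq V_\alpha$. By induction on grades and the minimality of the memories of switches, $I\cap V_\alpha$ is therefore hereditary. The remaining assertions can be read off the definition.
\end{proof}

\section{The Term Forcing}\label{term}

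Until Lemma \ref{cardinals} the scheme is arbitrary.

\begin{definition}
Let $Y\subseteq Z$ be hereditary, with $Y\subseteq e(t)$ for all $t\notin Z$. In $V[G_Y]$, let $\UU(Y,Z)$ be the set of $u\in\PP$ whose domain is disjoint from $Z$. We order it by letting $u\leq v$ if a single $k\in G_Y$ forces $u(t)\leq v(t)$ for all $t$.
\end{definition}

In $\PP_Z\ast\dot\UU(Y,Z)$ we use only the dense set of conditions $(n,\check u)$. Thus $(n',u')\leq(n,u)$ means that $n'\leq n$ and $n'\restr Y\force u'(t)\leq u(t)$ for all $t$. Redefine $u'(t)$ to be $u(t)$ when $n'\restr Y$ is not in the generic filter. This shows that every extension of $(n,u)$ is equivalent to one with $u'\leq^*u$.

The map $(n,u)\mapsto n\cup u$ is a projection onto $\PP$. Indeed, if $p\leq n\cup u$, then $(p\restr Z,[p,n\cup u]\restr(I\setminus Z))$ extends $(n,u)$ and is mapped to a condition equivalent to $p$.

For $Y=\emptyset$ and $Z=I_{<\sigma}$ we obtain the poset $\TT_{\geq\sigma}$ of conditions with grades at least $\sigma$, ordered by $\leq^*$. It is $\sigma$-directed closed, and it is the product of its parts $\TT_\rho$ of the various grades $\rho\geq\sigma$. It is itself the forcing of a scheme with empty memories. We write $T_{\geq\sigma}$ for a generic filter.

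\begin{lemma}\label{cover}
The pair $(V,V[G])$ has $\sigma$-covering for every uncountable grade $\sigma$. If $\sigma$ is a successor grade, then all sequences of ordinals of length less than $\sigma$ in $V[G]$ lie in $V[G_{<\sigma}]$.
\end{lemma}

\begin{proof}
For a successor grade, apply Easton's Lemma to $\PP_{<\sigma}\times\TT_{\geq\sigma}$. Now let $\sigma=\nu^+$. A set of size $\nu$ is a union of $\cf^V(\nu)$ pieces of smaller size. Cover each piece by a set of $V$ of size less than $\nu$, and cover the family of these sets by a family in $V$ of size less than $\nu$. Then take the union of its members of size at most $\nu$.
\end{proof}

\begin{lemma}\label{termclosed}
Suppose that $\sigma$ is a successor grade and all coordinates outside $Z$ have grade at least $\sigma$. Then $\UU(Y,Z)$ is $\sigma$-directed closed in $V[G_Y]$. Moreover, if $\dot\Delta$ is forced to be a directed subset of a fixed set $\Delta_0\in V$ of size less than $\sigma$, then a single $u$ is forced to be a lower bound of $\dot\Delta$.
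\end{lemma}

\begin{proof}
By Lemma \ref{cover} it suffices to prove the second statement. For $t\in\bigcup_{v\in\Delta_0}\dom(v)$, the set $\{v(t);\ v\in\dot\Delta\}$ has a $\PP_{e(t)}$-name, because $Y\subseteq e(t)$, and it is forced to be directed. Let $u(t)$ name a lower bound. Any $k$ forcing $v\in\dot\Delta$ witnesses $u\leq v$.
\end{proof}

From now on, $\PP$ is the forcing of the main scheme and $G$ is generic for it.

\begin{lemma}\label{cardinals}
In $V[G]$, the cardinal $\Theta$ is regular and the infinite regular cardinals below it are exactly the grades. For each grade $\sigma$ we have $2^\sigma=E(\sigma)$. If $\nu<\Theta$ is a singular strong limit cardinal of $V[G]$, then $2^\nu=\nu^+$.
\end{lemma}

\begin{proof}
By Lemma \ref{cover}, $\Theta$ and the grades remain regular. For $\sigma\geq\omega_1$, unboundedly many $\alpha<\sigma'$ have $\dot\QQ_\alpha={\rm Coll}(\sigma,\alpha)$, by the Laver property. So $\sigma'$ becomes $\sigma^+$.

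The values of the switches $(\sigma,\emptyset,\eta)$, read in blocks of length $\sigma$, give $E(\sigma)$ distinct subsets of $\sigma$. Conversely, $|\PP_{<\sigma'}|\leq E(\sigma)$ by induction, and every subset of $\sigma$ lies in $V[G_{<\sigma'}]$.

Finally, let $\nu$ be a singular strong limit in $V[G]$, and take $\sigma\in S$ with $\cf^V(\nu)<\sigma<\nu$. Then $|\PP_{<\sigma}|<\nu$, so $2^\nu$ is at most $(\nu^\sigma)^V$. This equals $\nu^+$ by Solovay's theorem.
\end{proof}

For $\kappa\in S$, a \emph{$\kappa$-enlargement} of $I$ is a scheme obtained by adding coordinates of grade less than $\kappa$, while the old coordinates keep their grades, memories and names.

\begin{lemma}\label{enlarge}
If $G'$ is generic for a $\kappa$-enlargement $I'$ and induces $G$, then $(V[G],V[G'])$ has $\kappa$-approximation.
\end{lemma}

\begin{proof}
The memories of the new coordinates lie in $I'_{<\kappa}$, so the quotient is equivalent to $\PP_{I'_{<\kappa}}/G_{<\kappa}$. Apply Lemma \ref{local} in $V[T_{\geq\kappa}]$. The square of this quotient is $\kappa$-c.c.\ in $V[T_{\geq\kappa}][G_{<\kappa}]$, hence also in the submodel $V[G]$. Now use Lemma \ref{unger}.
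\end{proof}

The next lemma supplies the embeddings needed at successors of singular cardinals.

\begin{lemma}\label{generic}
Let $\tau\in S$, $\kappa=\tau'$ and $W=V[T_{\geq\tau}]$. Let $\Ab\in V$ be the forcing of a scheme whose grades are less than $\tau$, and let $\Lambda\geq\kappa$. There is a $\Lambda$-supercompactness embedding $j:V[T_{\geq\kappa}]\to M$ with critical point $\kappa$, and there is $\RR\in W$, such that:
\begin{enumerate}
\item in $W$, the poset $\RR$ is $\tau$-closed, $\Ab^*:=j(\Ab)$ is $\tau$-local, and $\Ab$ is isomorphic to a restriction of $\Ab^*$;
\item if $A^*\times R$ is generic over $W$ and $A^*$ induces $A\subseteq\Ab$, then $j$ lifts to an embedding $j:W[A]\to N$;
\item if $\Ab=\PP_{<\tau}$, then $\Ab^*$ is, up to isomorphism, the forcing of a scheme in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The embedding exists by indestructibility. In $\Ab$ and $\TT_\tau$, domains, memories and sets of possible values have size less than $\kappa$. So $j$ maps each of these posets isomorphically onto the restriction of its image to the hereditary set of coordinates in the range of $j$. In particular $j(\TT_\tau)\cong\TT_\tau\times\RR$, where $\RR$ is the part on the other coordinates. Item (1) holds in $M$. It holds in $W$ because the two models have the same sequences of length less than $\tau$ from $M$. Item (2) follows from Silver's criterion.

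For (3), $j$ fixes all parameters in the definition of $\PP_{<\tau}$ except $E\restr\tau$. The models $V$, $V[T_{\geq\kappa}]$ and $M$ have the same $\tau$-sequences of ordinals. So $j(E\restr\tau)\in V$, and Definition \ref{mainscheme} with this function in place of $E$ gives the same poset below grade $\tau$ in $V$ and in $M$.
\end{proof}

In (2), $j[\Lambda]\in N$. Hence, for every $x\in W[A]$ of size at most $\Lambda$, the set $j[x]$ lies in $N$ and has size less than $j(\kappa)$ there.

\section{The Splitting Theorem}\label{splitting}

Fix $\kappa\in S$ and a successor grade $\sigma<\kappa$. In this section $\PP$ may also be the forcing of a $\kappa$-enlargement. Let $Y$ be $\emptyset$ or $K_\kappa$, let $\UU:=\UU(Y,I_{<\kappa})$, and let $\dot\RR$ be a $\PP_Y$-name for a $\sigma$-closed poset. We consider
$$\PP^+:=\PP_{<\kappa}\ast(\dot\UU\times\dot\RR).$$
Its conditions are pairs $(n,x)$, where $x=(u,\dot r)$, $u\in\UU$, and $\dot r$ is a $\PP_Y$-name for an element of $\dot\RR$. We call such an $x$ a \emph{variant}. We write $x(t)$, $n\cup x$ and $q\leq x$ for $u(t)$, $n\cup u$ and $q\leq u$. The relation $x\leq^*y$ means $\leq^*$ on the first components, and an inequality forced by $\one$ on the second. The map $(n,x)\mapsto n\cup x$ projects $\PP^+$ onto $\PP$. Every extension of $(n,x)$ is equivalent to some $(n',x')$ with $x'\leq^*x$.

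For $q\in\PP$, let $x^q:=([q,u]_{\geq\kappa},\dot r)$. The following facts come from Lemma \ref{mix} and the definitions.
\begin{itemize}
\item[(a)] $q_{<\kappa}\cup x^q\approx q$, and in particular $q\leq x^q$.
\item[(b)] If $q\leq y$, and $x$ is below $y$ in $\leq^*$ or in $\UU\times\RR$, then so is $x^q$.
\item[(c)] If $q$ is below all terms of a $\leq^*$-decreasing sequence of fewer than $\sigma$ variants, then the sequence has a $\leq^*$-lower bound $x$ with $q\leq x$.
\end{itemize}

Let $\dot b$ be a $\PP^+$-name for a function $\mu\to2$. We say that $n\in\PP_{<\kappa}$ \emph{separates $x$ and $y$ at $\xi$} if $(n,x)$ and $(n,y)$ decide $\dot b(\xi)$ differently. We say that $q\in\PP$ \emph{separates $x$ and $y$ on $X$} if the conditions that separate them at some $\xi\in X$ are predense below $q_{<\kappa}$. This persists when $q$ is extended and when $x,y$ are $\leq^*$-extended.

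\begin{theorem}[Splitting Theorem]\label{split}
Suppose that $q\leq x$ and that $(q_{<\kappa},x)$ forces $\dot b\notin V[\dot G]$. Let $\rho<\sigma$. There are $q'\leq_\sigma q$, variants $x_\zeta\leq^*x$ for $\zeta<\rho$, and $X\subseteq\mu$ of size less than $\sigma$, such that $q'\leq x_\zeta$ for all $\zeta$, and $q'$ separates $x_\zeta$ and $x_{\zeta'}$ on $X$ whenever $\zeta\neq\zeta'$.
\end{theorem}

The point is that one condition $q'$ puts all the $x_\zeta$ into the quotient, although the part of $q$ below grade $\sigma$ has not been extended. This is what makes it possible to repeat the construction infinitely often.

\begin{proof}
We first split a single variant below a single condition of $\PP_{<\sigma}$.

\begin{claim}\label{single}
For every $a\leq q_{<\sigma}$ there are $a'\leq a$, $q'\leq_\sigma q$ and $x_0,x_1\leq^*x$ such that $q'\leq x_0,x_1$ and $a'\cup q'_{[\sigma,\kappa)}$ separates $x_0$ and $x_1$ at some $\xi$.
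\end{claim}

\begin{proof}
Replacing $x$ by $x^q$, assume $q_{<\kappa}\cup x\approx q$. Take a generic $G$ containing $a\cup q_{\geq\sigma}$. Since $\dot b$ is forced to be new, $(a\cup q_{[\sigma,\kappa)},x)$ has two extensions in $\PP^+/G$ that decide some $\dot b(\xi)$ differently. Choose $p\in G$ below both of their projections. We obtain $y_0,y_1\leq^*x$ such that
$$p\leq a\cup q_{\geq\sigma},\qquad p\leq y_0,y_1,\qquad p_{<\kappa}\text{ separates $y_0$ and $y_1$ at $\xi$}.$$
Replacing $p_{\geq\sigma}$ by $[p,q]_{\geq\sigma}$, assume $p_{\geq\sigma}\leq^*q_{\geq\sigma}$. Replacing $y_i$ by $y_i^p$, assume also that
\begin{equation}\label{agree}
p\restr e(t)\force y_0(t)=y_1(t)=p(t)\quad\text{for all $t$ of grade at least $\kappa$}.
\end{equation}

Choose $\eta<\sigma$ such that $\dom(p)$ contains no switch of the form $(\sigma,c,\eta)$. For $t$ of grade at least $\kappa$, let
$$c_t:=\dom(p_{<\sigma})\cap e(t),\qquad \beta_t:=(\sigma,c_t,\eta).$$
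By Lemma \ref{memory}, $\beta_t\in e(t)$ and $c_t\subseteq e(\beta_t)$. There are fewer than $\sigma$ distinct $\beta_t$. Indeed, $\dom(p_{<\sigma})$ is finite if $\sigma=\omega_1$, and otherwise it has size less than the inaccessible $\sigma$.

Let $z$ be the variant with the same second component as $x$ such that $z(t)$ names $y_i(t)$, where $i$ is the value of $\beta_t$. Then $z\leq^*x$, and $p_{<\kappa}\cup z\approx p$ by (\ref{agree}). Extend $(p_{<\kappa},z)$ to a condition $(n,x_0)$ that decides $\dot b(\xi)$, with $x_0\leq^*z$. Choose $\epsilon<2$ such that $(p_{<\kappa},y_\epsilon)$ decides $\dot b(\xi)$ the other way. Let $x_1$ have the same second component as $y_\epsilon$, and let
$$x_1(t):=\begin{cases}x_0(t)&\text{if $p\restr e(t)$ is in the generic filter, or $\beta_t$ has value $\epsilon$,}\\ y_\epsilon(t)&\text{otherwise.}\end{cases}$$
In the first case $z(t)=y_\epsilon(t)$. So $x_1\leq^*y_\epsilon$, and $n$ separates $x_0$ and $x_1$ at $\xi$.

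It remains to find $q'$. Let $w$ be $[n,p]_{[\sigma,\kappa)}$, modified at the switches $\beta_t$ as follows: $w(\beta_t)$ names $[n,p](\beta_t)$ if $p\restr c_t$ is in the generic filter, and names $\epsilon$ otherwise. Since $\beta_t\notin\dom(p)$, we have $w\leq^*p_{[\sigma,\kappa)}$. Since $n_{<\sigma}\leq p_{<\sigma}$, Lemma \ref{mix}(1) gives $n_{<\sigma}\cup w\approx n$. Put
$$a':=n_{<\sigma},\qquad q':=q_{<\sigma}\cup w\cup x_0.$$
Then $q'\leq^*q_{<\kappa}\cup x\approx q$, so $q'\leq_\sigma q$. Clearly $q'\leq x_0$.

To see that $q'\leq x_1$, fix $t$ and a generic $g\subseteq\PP_{e(t)}$ containing $q'\restr e(t)$. If $p\restr c_t\notin g$, then $\beta_t$ has value $\epsilon$, by the definition of $w$. If $p\restr c_t\in g$, then $g$ contains the restriction to $e(t)$ of
$$p_{<\sigma}\cup w\cup x_0\leq^*p_{<\kappa}\cup z\approx p,$$
and so $p\restr e(t)\in g$. In both cases $x_1(t)=x_0(t)=q'(t)$.
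\end{proof}

\begin{claim}\label{pair}
Suppose $x_0,x_1\leq^*x$, $q\leq x_0,x_1$ and $a\leq q_{<\sigma}$. There are $a''\leq a$, $q''\leq_\sigma q$ and $x_i'\leq^*x_i$ such that $q''\leq x'_0,x'_1$ and $a''\cup q''_{[\sigma,\kappa)}$ separates $x_0'$ and $x_1'$ at some $\xi$.
\end{claim}

\begin{proof}
Apply Claim \ref{single} to $x_0$, obtaining $a'$, $q'$, $\xi$ and two variants $y_0,y_1\leq^*x_0$. Extend $(a'\cup q'_{[\sigma,\kappa)},x_1^{q'})$ to a condition $(n,x_1')$ that decides $\dot b(\xi)$, with $x_1'\leq^*x_1^{q'}$. Let
$$a'':=n_{<\sigma},\qquad q'':=q_{<\sigma}\cup[n,q']_{[\sigma,\kappa)}\cup x_1'.$$
By (a) we have $q''\leq_\sigma q'$, so $q''\leq y_0,y_1,x_1'$. Moreover $a''\cup q''_{[\sigma,\kappa)}\approx n$ separates $x_1'$ from one of $y_0,y_1$. Call that one $x_0'$.
\end{proof}

Given a pair of variants, apply Claim \ref{pair} repeatedly, each time to some $a\leq q_{<\sigma}$ incompatible with all the conditions $a''$ obtained so far. At limit stages use Lemma \ref{mix}(3) and (c). As $\PP_{<\sigma}$ is $\sigma$-c.c., we reach a maximal antichain in fewer than $\sigma$ steps. The resulting $q'$ separates the resulting variants on a set of size less than $\sigma$. To prove the theorem, start with $x_\zeta=x$ for all $\zeta<\rho$ and treat the pairs one after the other in this way.
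\end{proof}

\section{The Preservation Theorems}\label{preservation}

The first theorem adapts Silver's branch lemma, in the form given by Unger \cite{UngerFr}.

\begin{theorem}[First Preservation Theorem]\label{first}
Let $\kappa\in S$ and let $\chi$ be a grade with $\chi'<\kappa\leq E(\chi)$. Let $G'$ be generic for a $\kappa$-enlargement and induce $G$. Define $\PP^+$ for this enlargement as in \S\ref{splitting}, with $\sigma=\chi'$ and $Y=K_\kappa$. If $F$ is a $(\kappa,\mu)$-tree of $V[G]$, then every cofinal branch of $F$ added by $\PP^+/G'$ lies in $V[G]$.
\end{theorem}

\begin{proof}
By Lemma \ref{enlarge}, it suffices to show that such a branch lies in $V[G']$. Suppose that $(n,x)$ forces that $\dot F$ is a $(\kappa,\mu)$-tree of $V[\dot G]$ and that $\dot b$ is a cofinal branch outside $V[\dot G']$. Let $q:=n\cup x$.

The switches $(\chi,\emptyset,\eta)$ all have the same memory $Z\subseteq Y$. For $\xi<\chi$ there are fewer than $\sigma$ many $\PP_Z$-names for elements of ${}^\xi2$. Well-order these names. For $s\in{}^\xi2\cap V[G_Z]$, let $\hat s$ be the first name whose interpretation is $s$.

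By recursion on $\xi<\chi$ we choose, for each such name $\dot s$, variants $x_{\dot s}^0,x_{\dot s}^1\leq^*x_{\dot s}\leq^*x$ and a set $X_{\dot s}$ of size less than $\sigma$. Along the way we extend $q$ in the order $\leq_\sigma$. We require:
\begin{enumerate}
\item $q\leq x_{\dot s}^0,x_{\dot s}^1$, and $q$ separates them on $X_{\dot s}$;
\item $\PP_Y$ forces that, if $s$ is the interpretation of $\dot s$, then $x_{\dot s}$ is below $x^{s(\zeta)}_{\widehat{s\restr\zeta}}$ in $\UU\times\RR$ for all $\zeta<\xi$.
\end{enumerate}
At stage $\xi$, the conditions listed in (2) are forced to form a decreasing sequence below $x$, drawn from a fixed set of fewer than $\sigma$ variants. By Lemma \ref{termclosed} and the closure of $\dot\RR$, a single variant $y\leq^*x$ is forced to be a lower bound. Put $x_{\dot s}:=y^q$, which satisfies (2) by (b), and apply the Splitting Theorem to it. The whole construction has fewer than $\sigma$ steps. Let $q$ now denote the final condition, and let $X$ be the union of the sets $X_{\dot s}$.

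Take $G'\ni q$. For $\gamma<\kappa$, define $s_\gamma\in{}^\chi2$ by letting $s_\gamma(\zeta)$ be the value of the switch $(\chi,\emptyset,\chi\cdot\gamma+\zeta)$. These functions lie in $V[G_Y]$, and by density they are distinct. Their proper initial segments lie in $V[G_Z]$, since a single condition can decide fewer than $\chi$ of these values as $\PP_Z$-names. So for $s=s_\gamma$ the sequence
$$\big\langle x^{s(\zeta)}_{\widehat{s\restr\zeta}};\ \zeta<\chi\big\rangle$$
belongs to $V[G_Y]$ and has a lower bound $y_\gamma$ in $\UU\times\RR$. By (a) and (b), $y_\gamma^q$ is still a lower bound and $(q_{<\kappa},y_\gamma^q)\in\PP^+/G'$. Extend this condition in the quotient so as to force $\dot b\restr X=f_\gamma$ for some $f_\gamma\in\lev_X$. If $\gamma\neq\delta$, apply (1) to the longest common initial segment of $s_\gamma$ and $s_\delta$ to see that $f_\gamma\neq f_\delta$. Thus $|\lev_X|\geq\kappa$ in $V[G']$. This is a contradiction, as $\kappa$ is preserved.
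\end{proof}

For the rest of this section, fix a limit point $\nu<\Theta$ of $S$. Let $\lambda:=\nu^+$ and $\theta:=\cf^V(\nu)$, and fix $\sigma\in S$ with $\theta<\sigma<\nu$. Choose a sequence $\langle\nu_i;\ i<\theta\rangle\in V$ of members of $S$, cofinal in $\nu$, with $\nu_0=\sigma$ and $\nu_i>\sup_{k<i}\nu_k''$. Let $F$ be a $(\lambda,\mu)$-tree of $V[G]$, and let $\ZZ:=([\mu]^{<\lambda})^V$. By Lemma \ref{cover}, $\ZZ$ remains cofinal in $[\mu]^{<\lambda}$ after forcing with any scheme.

The next proof is modelled on the branch lemma of \cite{MS}.

\begin{theorem}[Second Preservation Theorem]\label{second}
If $G_{<\sigma}\times T_{\geq\sigma}$ induces $G$, then every cofinal branch of $F$ in $V[G_{<\sigma}\times T_{\geq\sigma}]$ lies in $V[G]$.
\end{theorem}

\begin{proof}
Write $\PP^\kappa:=\PP_{<\kappa}\times\TT_{\geq\kappa}$, and regard it as the set $\PP$ with a finer order. Let $\sigma_i:=\nu_i'$ and $\kappa_i:=\nu_i''$. By Lemma \ref{mix}, the identity projects $\PP^\sigma$ onto $\PP^{\kappa_i}$. Apply Lemma \ref{local} in $V[T_{\geq\kappa_i}]$ to the identity map from $\PP_{<\sigma}\times\TT_{[\sigma,\kappa_i)}$ to $\PP_{<\kappa_i}$. It shows that every cofinal branch in the $\PP^\sigma$-extension lies in the $\PP^{\kappa_i}$-extension.

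Suppose that $p\in\PP^\sigma$ forces that $\dot b$ is a cofinal branch outside $V[\dot G]$. For each $i$, we can extend $p_{\geq\sigma}$ along a maximal antichain of $\PP_{<\sigma}$ and mix names, to get a $\PP^{\kappa_i}$-name $\dot b_i$ with $p\force\dot b=\dot b_i$. As $\theta<\sigma$, we may assume that this holds for all $i$. Then $p$, as a condition of $\PP^{\kappa_i}$, forces $\dot b_i\notin V[\dot G]$.

We define $u_s\in\TT_{\geq\sigma}$ for $s\in\prod_{k<i}\nu_k$ and $i\leq\theta$, so that $u_s$ is $\leq^*$-decreasing along initial segments. Along the way we extend a condition $q$ in the order $\leq_\sigma$, keeping $q\leq u_s$ for all $s$. We start with $q=p$ and $u_\emptyset=p_{\geq\sigma}$.

At stage $i<\theta$ there are at most $\nu_i$ nodes $s$, and we treat them in turn. For each, apply the Splitting Theorem with the parameters $\sigma_i$, $\kappa_i$, $Y=\emptyset$, trivial $\RR$ and $\rho=\nu_i$ to the name $\dot b_i$ and the variant $(u_s)_{\geq\kappa_i}$. Let $u_{s^\frown\zeta}$ be the $\zeta$-th variant obtained, together with $(u_s)_{<\kappa_i}$. The extensions of $q$ made at this stage are $\leq_{\sigma_i}$-decreasing, so they have a lower bound. At a limit stage $i\leq\theta$, first take a lower bound $q$. Then let $u_s:=[q,y]_{\geq\sigma}$, where $y$ is a $\leq^*$-lower bound of the earlier conditions along $s$. Let $X\in\ZZ$ be the union of the separating sets.

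Take $G$ containing the final $q$. For $s\in(\prod_{i<\theta}\nu_i)^V$ we have $p_{<\sigma}\cup u_s\approx q$, so this condition is in $\PP^\sigma/G$. Extend it there so as to force $\dot b\restr X=f_s$ for some $f_s\in\lev_X$. Suppose that $s$ and $s'$ first differ at $i$. Then some member of $G_{<\kappa_i}$ separates $(u_{s\restr i+1})_{\geq\kappa_i}$ and $(u_{s'\restr i+1})_{\geq\kappa_i}$ at a point of $X$, with respect to $\dot b_i$. Hence $f_s\neq f_{s'}$. By K\"onig's theorem there are at least $\lambda$ such $s$, so $|\lev_X|\geq\lambda$, a contradiction.
\end{proof}

In $V[G]$, enumerate $\lev_X$ as $\{f^\eta_X;\ \eta<\nu\}$ for each $X\in\ZZ$, with repetitions if necessary. Call $f^\eta_X$ \emph{$\rho$-low} if $\eta<\rho$. Let $\mathcal B$ be the family of all sets of at most $\nu$ cofinal branches of $F$, as computed in $V[G]$.

The last part of the next proof is the usual argument for systems of branches; compare \cite[\S3]{Neeman} and \cite[\S2]{six}.

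\begin{theorem}[Third Preservation Theorem]\label{third}
Let $V'=V[T_{\geq\sigma}\times H]$, where $H$ is generic for the forcing $\mathbb H\in V$ of a scheme with grades less than $\sigma$. Suppose that $V[G]\subseteq V'$ and that all cofinal branches of $F$ in $V'$ lie in $V[G]$. Let $\rho\in S\cap[\sigma,\nu)$. In $V'$, let $\Phi\subseteq\mathcal B\times\ZZ$ be such that $\Phi_B:=\{X;\ (B,X)\in\Phi\}$ is cofinal in $\ZZ$ for every $B\in\mathcal B$.

Then in $V'$ there are $\Phi_0\subseteq\Phi$ of size less than $\rho'''$ and $X_0\in\ZZ$ with the following property. For every $X'\in\ZZ$ containing $X_0$ there is $(B,X)\in\Phi_0$ with $X\subseteq X'$ such that
\begin{equation}\label{block}
\text{if $f\in\lev_{X'}$ and $f\restr X$ are both $\rho$-low, then $f\restr X\in B\restr X$.}
\end{equation}
\end{theorem}

\begin{proof}
Suppose not. Apply Lemma \ref{generic} with $\tau=\rho''$, $\Ab=\mathbb H\times\TT_{[\sigma,\tau)}$ and $\Lambda\geq|\Phi|,|\ZZ|$. Then $V'=W[A]$. Let $V'':=W[A^*]$. In $V''[R]$ we have $j:V'\to N$ with critical point $\rho'''$.

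In $N$, the set $j[\Phi]$ has size less than $j(\rho''')$, and $\bigcup j[\ZZ]$ is contained in a member of $j(\ZZ)$. By elementarity there is $X'\in j(\ZZ)$ containing $\bigcup j[\ZZ]$ for which (\ref{block}) fails for every pair in $j[\Phi]$. Let $g_\delta$, for $\delta<\rho$, be the $\rho$-low nodes of $j(F)$ on level $X'$, and put $b_\delta(\xi):=g_\delta(j(\xi))$ for $\xi<\mu$. The $\rho$-low nodes on level $j(X)$ are the $j(f_X^\eta)$ with $\eta<\rho$. Therefore:
\begin{equation}\label{escape}
\text{for each $(B,X)\in\Phi$, some $b_\delta\restr X$ is $\rho$-low and not in $B\restr X$.}
\end{equation}

By Lemma \ref{local}, every cofinal branch in $V''$ lies in $V'$, hence in $V[G]$. The pair $(V,V''[R])$ has $\tau$-covering, by Easton's Lemma over $W$. Covering a set of names, we find $B\in\mathcal B$ that contains all those $b_\delta\in V''$ which are cofinal branches. Similarly we find $X_1\in\ZZ$ such that $b_\delta\restr X_1\notin F$ for all other $b_\delta\in V''$. Let $J:=\{X\in\Phi_B;\ X\supseteq X_1\}$. For $X\in J$, the function $b_\delta$ given by (\ref{escape}) is not in $V''$.

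Discard the $b_\delta$ that lie in $V''$ and reindex, with repetitions if necessary. Some $(a,r)\in A^*\times R$ forces over $W$ that no $\dot b_\delta$ lies in $V''$, and that for each $X\in\dot J$ some $\dot b_\delta\restr X$ is $\rho$-low. Here $\dot J$ is an $\Ab^*$-name.

Work in $W$. Given $r_0,r_1\leq r$, $\delta<\rho$ and $a_0\leq a$, we can extend $a_0,r_0,r_1$ so that $(a_0,r_0)$ and $(a_0,r_1)$ decide some $\dot b_\delta(\xi)$ differently. To do so, split $r_0$ at some $\xi$ and then extend $r_1$ to decide $\dot b_\delta(\xi)$. Since $\Ab^*$ is $\tau$-c.c.\ and $\RR$ is $\tau$-closed, we may iterate this along maximal antichains. We obtain $r_\zeta\leq r$ for $\zeta<\rho'$, and a set $X_2\in V$ of size less than $\tau$, such that in $V''$, for all $\delta$ and all $\zeta\neq\zeta'$, the conditions $r_\zeta$ and $r_{\zeta'}$ decide $\dot b_\delta$ differently at some point of $X_2$.

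In $V''$, choose $X\in J$ containing $X_2$. Extend each $r_\zeta$ so as to force $\dot b_\delta\restr X=f_X^\eta$ for particular $\delta,\eta<\rho$. Now $\rho'$ is a cardinal in $V''$, because $\Ab^*$ is the product in $W$ of the $\rho'$-local poset $j(\mathbb H\times\TT_{[\sigma,\rho')})$ and the $\rho'$-closed poset $j(\TT_{\rho'})$. So two different $\zeta$ give the same pair $(\delta,\eta)$, a contradiction.
\end{proof}

\section{The Final Theorem}\label{final}

\begin{theorem}\label{teorema}
In $V[G]$, the super tree property holds:
\begin{enumerate}
\item at every $\kappa\in S$ such that $\chi'<\kappa\leq E(\chi)$ for some grade $\chi$;
\item at $\nu^+$, for every limit point $\nu<\Theta$ of $S$.
\end{enumerate}
\end{theorem}

We prove (1) and (2) in Parts 1 and 2. In Part 3 we deduce Theorems \ref{mainA} and \ref{mainB}.

\subsection*{Part 1}

Let $F$ be a $(\kappa,\mu)$-tree of $V[G]$ and let $D$ be an $F$-level sequence. Let $\tau$ be the grade with $\tau'=\kappa$, and put $\sigma:=\chi'\leq\tau$, $K:=K_\kappa$ and $\UU:=\UU(K,I_{<\kappa})$. By Lemma \ref{termclosed}, $\UU$ is $\kappa$-directed closed in $V[G_K]$. For a large enough $\Lambda\geq\mu,|\PP|$, take a $\Lambda$-supercompactness embedding $j:V\to M$ with critical point $\kappa$ and $j(\ell_\kappa)(\kappa)=\dot\UU$.

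In $j(I)$, the grade after $\tau$ is $j(\kappa)$. The ordinal $\kappa$ is a Laver coordinate of grade $\tau$, with memory $K$ and name $\dot\UU$. Let $L$ be the set of coordinates of $j(I)$ of grade at most $\tau$, other than the Laver coordinates $\alpha\geq\kappa$. Then $L$ is hereditary, and the memories of its members have size less than $\kappa$. The map $j$ identifies $I_{<\kappa}$ and its forcing with a hereditary part of $L$ and its forcing. Under this identification, $L\cup I_{\geq\kappa}$ is a $\kappa$-enlargement of $I$.

Every coordinate of $j(I)$ outside $L\cup\{\kappa\}$ has grade at least $\tau$, and its memory includes $K\cup\{\kappa\}$. Let $\RR$ be the poset $\UU(K,L\cup\{\kappa\})$ of the scheme $j(I)$. It is $\sigma$-closed in $M[G_K]$. It is therefore $\sigma$-closed in $V[G_K]$, since $\PP_K$ is $\kappa$-c.c.\ and ${}^\Lambda M\subseteq M$. By \S\ref{term}, $j(\PP)$ is a projection of
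$$\PP^+=\PP_L\ast(\dot\UU\times\dot\RR),$$
and this is the poset of \S\ref{splitting} for our enlargement.

We define a master condition $m\in\RR$. Let $\dot U$ name the generic filter at the coordinate $\kappa$. For $t\in\bigcup_{u\in\UU}\dom(j(u))$, let $m(t)$ name a lower bound of $\{j(u)(t);\ u\in\dot U\}$. This set has a $j(\PP)_{e(t)}$-name, because $\kappa\in e(t)$. It is directed: if $k\in G_K$ witnesses $u\leq v$, then $j(k)=k$ forces $j(u)(t)\leq j(v)(t)$. As $\gr(t)\geq j(\kappa)>|\UU|$, the lower bound exists and $m$ has a legitimate domain.

Force over $V[G]$ to get a filter $G'$ for the enlargement, and then a filter $G_L\ast(U\times R)$ for $\PP^+$ that induces $G'$ and has $m\in R$. Let $G^*\subseteq j(\PP)$ be the induced filter. It contains $j(n)$ for $n\in G_{<\kappa}$. It contains $j(u)$ for $u\in U$, by the choice of $m$. The conditions $n\cup u$ generate $G$, so $j$ lifts to $j:V[G]\to M[G^*]$.

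Let $f^*:=j(D)(j[\mu])$ and define $b(\xi):=f^*(j(\xi))$ for $\xi<\mu$. For $X\in[\mu]^{<\kappa}$ in $V[G]$, we have $j(X)=j[X]$ and $j(\lev_X)=j[\lev_X]$, so $b\restr X\in\lev_X$. By the First Preservation Theorem, $b\in V[G]$. Now $j(b)\restr j[\mu]=j(D)(j[\mu])$, and $j[\mu]\in j(C)$ for every club $C$ of $V[G]$. By elementarity, $b$ is ineffable for $D$.

\subsection*{Part 2}

We use the notation of \S\ref{preservation}. Suppose that the $F$-level sequence $D\in V[G]$ has no ineffable branch. Force over $V[G]$ to get $T_{\geq\sigma}$, and put $W:=V[T_{\geq\sigma}]$. Apply Lemma \ref{generic} with $\tau=\sigma$, $\Ab=\PP_{<\sigma}$ and $\Lambda\geq|\ZZ|$. Force to get $A^*\times R$ with $A=G_{<\sigma}$, and let $j:W[A]\to N$ be the resulting embedding, whose critical point is $\sigma'$.

By Lemma \ref{local} and the Second Preservation Theorem, all cofinal branches of $F$ in $V':=W[A^*]$ lie in $V[G]$. So, by Lemma \ref{generic}(3), the Third Preservation Theorem applies to $V'$.

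In $V[T_{\geq\sigma'}]$, the family $\ZZ$ is closed under unions of fewer than $\sigma'$ members. Hence $X^*:=\bigcup j[\ZZ]$ belongs to $j(\ZZ)$. Following \cite{HS}, let $f^*:=j(D)(X^*)$. For $X\in\ZZ$, let $m(X)$ be the least $i<\theta$ such that $f^*\restr j(X)$ is $j(\nu_i)$-low. It exists because $j(\nu)=\sup_{i<\theta}j(\nu_i)$.

\begin{claim}\label{avoid}
If $B\in\mathcal B$, then $f^*\restr j(X)\notin j(B\restr X)$ for all sufficiently large $X\in\ZZ$.
\end{claim}

\begin{proof}
No member of $B$ is ineffable, so in $V[G]$ we have $D(X)\notin B\restr X$ on a club. Let $h$ be given for this club by Menas's theorem. For each $X\in\ZZ$, the set $\bigcup h[[X]^{<\omega}]$ is covered by a member of $\ZZ$. So $X^*$ is closed under $j(h)$, and $f^*\notin j(B)\restr X^*$.

Choose $X_0\in\ZZ$ on which the members of $B$ are pairwise different. At most one member of $j(B)$ agrees with $f^*$ on $j(X_0)$. If there is one, it differs from $f^*$ on $j(X_1)$ for some $X_1\in\ZZ$. Every $X\supseteq X_0\cup X_1$ is as required.
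\end{proof}

The forcing $\RR$ adds no $\theta$-sequences of ordinals over $V'$, so any $\theta$ members of $\ZZ$ in $V'[R]$ have an upper bound in $\ZZ$. It follows that, for some $i_0<\theta$, the set $\{X;\ m(X)\leq i_0\}$ is cofinal. Fix $(a_0,r_0)\in\Ab^*\times\RR$ that forces this over $W$, together with our assumptions on $F$ and $D$.

\begin{claim}\label{options}
In $W$, let $r\leq r_0$ and $i_0\leq i<\theta$. There are a set $\mathcal R(r,i)$ of at most $\nu_i'''$ extensions of $r$ and a set $X(r,i)\in\ZZ$ with the following property. For all $X'\in\ZZ$ containing $X(r,i)$ and all $a\leq a_0$, there are $a'\leq a$ and $r'\in\mathcal R(r,i)$ such that $(a',r')\force\dot m(X')>i$.
\end{claim}

\begin{proof}
Work in $W[A^*]$ for an arbitrary generic $A^*\ni a_0$. Let $\Phi$ be the set of pairs $(B,X)\in\mathcal B\times\ZZ$ for which some $r_{B,X}\leq r$ forces
$$\dot m(X)\leq i\quad\text{and}\quad\dot f^*\restr j(X)\notin j(B\restr X).$$
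Each $\Phi_B$ is cofinal, by Claim \ref{avoid} and the choice of $i_0$. Let $\Phi_0$ and $X_0$ be given by the Third Preservation Theorem for $\rho=\nu_i$.

For $X'\supseteq X_0$, take $(B,X)\in\Phi_0$ satisfying (\ref{block}). Then $r_{B,X}\force\dot m(X')>i$. Otherwise, in some extension, $f^*\restr j(X')$ and $f^*\restr j(X)$ would both be $j(\nu_i)$-low, with the latter outside $j(B\restr X)$. By elementarity this would contradict (\ref{block}).

Finally, $\Ab^*$ is $\sigma$-c.c. So in $W$ we can cover all possible values of $X_0$ by one $X(r,i)\in\ZZ$, and all possible values of $\{r_{B,X};\ (B,X)\in\Phi_0\}$ by one set $\mathcal R(r,i)$ of the required size.
\end{proof}

Work in $W$. Choose an increasing sequence of sets $\mathcal R_i$ of extensions of $r_0$, for $i_0\leq i<\theta$, such that:
\begin{itemize}
\item $r_0\in\mathcal R_i$ and $|\mathcal R_i|\leq\nu_i'''$;
\item $\mathcal R(r,i)\subseteq\mathcal R_i$ for all $r\in\mathcal R_i$;
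\item every decreasing sequence in $\mathcal R_i$ of length less than $\sigma$ has a lower bound in $\mathcal R_i$.
\end{itemize}
This is possible because $\nu_i'''$ is inaccessible in $V$ and $W$ has no new sequences of ordinals of length less than $\sigma$. There are at most $\nu$ sets $X(r,i)$ with $r\in\mathcal R_i$. Fix one $X'\in\ZZ$ containing all of them.

We build a decreasing sequence of conditions $r^i\in\mathcal R_i$ such that
$$(a_0,r^i)\force\dot m(X')>i.$$
At stage $i$, start from a lower bound in $\mathcal R_i$ of the earlier conditions. Apply Claim \ref{options} repeatedly, extending within $\mathcal R_i$, until the conditions $a'$ obtained form a maximal antichain below $a_0$. This takes fewer than $\sigma$ steps, so there is a lower bound $r^i\in\mathcal R_i$.

Since $\theta<\sigma$, the conditions $r^i$ have a lower bound $r$. Then $(a_0,r)$ forces $\dot m(X')>i$ for all $i<\theta$, which is absurd. This proves Theorem \ref{teorema}. \qed

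\subsection*{Part 3}

By Lemma \ref{cardinals}, the regular cardinals of $V[G]$ in $[\aleph_2,\Theta)$ are the members of $S$ and the successors of the limit points of $S$. The latter have the super tree property by Theorem \ref{teorema}(2).

Let $\kappa=\tau'\in S$. If $\tau=\chi'$ is a successor grade, then $\chi'<\kappa=\chi''\leq E(\chi)$, and Theorem \ref{teorema}(1) applies. Otherwise $\tau=\nu^+$ for a limit point $\nu$ of $S$. If $\nu$ is not a strong limit in $V[G]$, then $E(\chi)\geq\nu$ for some grade $\chi<\nu$. As $E(\chi)\in S\cup\{\Theta\}$, this gives $E(\chi)\geq\kappa$, and the theorem applies again. If $\nu$ is a strong limit in $V[G]$, then $2^\nu=\nu^+$ by Lemma \ref{cardinals}, and the tree property fails at $\kappa=\nu^{++}$ by Specker's theorem.

For Theorem \ref{mainA}, choose $\Omega\in S$ such that the grades below $\Omega$ have order type greater than $\alpha+1$, and let $E(\sigma):=\max(\Omega,\sigma'')$. Then $\Theta$ is inaccessible in $V[G]$, we have $2^{\aleph_0}=\Omega>\aleph_\alpha$, and the $V_\Theta$ of $V[G]$ is the required model.

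For Theorem \ref{mainB}, let $E$ be constant with value $\Theta$. Then $2^{\aleph_0}=\Theta$ is weakly inaccessible, and every uncountable limit cardinal below it is singular and not a strong limit. \qed

\end{document}
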